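\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\nn}{\nabla_{\!\nu}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\sD}{\mathsf D}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\sd}{\mathsf d}

\title{The sharp stability threshold for Boussinesq equations around stratified Couette flow on $\T\times\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

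\begin{document}
\maketitle

\begin{abstract}
We show that the Sobolev stability threshold of stably stratified Couette flow for the 3D Boussinesq equations on $\T\times\R^2$ is $\frac13$, when viscosity and thermal diffusivity both equal $\nu$ and the Brunt--V\"ais\"al\"a frequency satisfies $\beta>\frac12$. For every $\gamma>\frac13$, perturbations of size $\nu^\gamma$ in a high Sobolev norm, with integrable zero mode, give global solutions that stay Lipschitz close to the steady state and return to it. The best previous exponent was $\frac23$. For every $\gamma<\frac13$, some perturbations of size $\nu^\gamma$ change the shear by an amount of order one and bring the local Richardson number arbitrarily close to $\frac14$. The main tool is a version of Howard's transformation for viscous, time-dependent, three-dimensional flows.
\end{abstract}

\section{Introduction}
We study the Boussinesq system
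\[
\partial_t \mathbf u+\mathbf u\cdot\nabla\mathbf u+\nabla\mathbf p=\nu\Delta\mathbf u+\mathfrak g\vartheta e_2,\qquad
\partial_t\vartheta+\mathbf u\cdot\nabla\vartheta=\nu\Delta\vartheta,\qquad \nabla\cdot\mathbf u=0
\]
for $(x,y,z)\in\T\times\R^2$, near the steady state $\mathbf u=ye_1$, $\vartheta=1+\alpha y$, where $\alpha,\mathfrak g>0$. Put $\mathbf u=ye_1+u$, $\vartheta=1+\alpha y-\sqrt{\alpha/\mathfrak g}\,\theta$ and $\beta=\sqrt{\alpha\mathfrak g}$. Then
\begin{equation}\label{main}
\left\{\begin{aligned}
&\partial_tu+y\partial_xu+u^2e_1+u\cdot\nabla u+\nabla p=\nu\Delta u-\beta\theta e_2,\qquad\nabla\cdot u=0,\\
&\partial_t\theta+y\partial_x\theta-\beta u^2+u\cdot\nabla\theta=\nu\Delta\theta,\\
&(u,\theta)|_{t=0}=(u_{in},\theta_{in}).
\end{aligned}\right.
\end{equation}
The local Richardson number of the flow is
\[
\mathrm{Ri}=\frac{\beta^2-\beta\partial_y\theta}{(1+\partial_yu^1)^2+(\partial_yu^3)^2}.
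\]
It equals $\beta^2$ at the steady state, so $\beta>\frac12$ is the stable regime of Miles and Howard \cite{M61,H61}. We consider the following problem.

\textbf{Stability threshold}: find $\gamma_*$ such that, for data of size $\nu^\gamma$ in a sufficiently regular Sobolev norm,
\[
\gamma>\gamma_*\ \Rightarrow\ \text{stability},\qquad \gamma<\gamma_*\ \Rightarrow\ \text{instability for some data}.
\]
Here stability means that the solution is global, and that $\|\nabla(u,\theta)(t)\|_{L^\infty}$ tends to zero both as $t\to\infty$ and, uniformly in $t$, as $\nu\to0$.

For the homogeneous Navier--Stokes equations near Couette flow, stability is known with exponent $\frac13$ in two dimensions \cite{MZ22,WZ23}. In three dimensions it was proved with exponent $\frac32$ in \cite{BGM17} and with exponent $1$, the limit set by the lift-up effect, in \cite{WZ21}. For the 2D Boussinesq equations with $\beta>\frac12$, the exponent $\frac12$ of \cite{ZZ23} was lowered to $\frac13$ in \cite{RW26,K25}.

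In three dimensions, stratification removes the lift-up effect \cite{CD23}. Coti Zelati, Del Zotto and Widmayer \cite{CDW24} used the dispersion of internal waves to reach $\frac{11}{12}$ on $\T\times\R\times\T$ for $\beta>\frac12$. On $\T\times\R^2$, Chen and Zhang \cite{CZ26} reached $\frac23$ up to a logarithm, for all $\beta>0$ and comparable diffusivities. They asked what the sharp threshold is and how it depends on $\beta$. Their work builds on that of Li, Sun, Wang, Wei and Zhang \cite{LSWZ25}, who obtained $\frac23+$ for the Navier--Stokes--Coriolis system. For stratification perpendicular to the shear, see \cite{Y26}, and \cite{HLSWX26} for the exponent $\frac23+$ with rotation. These are all upper bounds for the threshold.

We prove that $\gamma_*=\frac13$ for every $\beta>\frac12$. Write $g_0=\frac1{2\pi}\int_\T g\,dx$ and $g_{\neq}=g-g_0$.

\begin{theorem}\label{thm1}
Let $\beta>\frac12$ and $\frac13<\gamma<1$. There are $s$ and $\nu_0>0$, depending on $\beta$ and $\gamma$, with the following property. If $0<\nu\le\nu_0$, $\nabla\cdot u_{in}=0$ and
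\[
\|(u_{in},\theta_{in})\|_{H^s}+\|(u_{0,in},\theta_{0,in})\|_{W^{s,1}}\le\epsilon:=\nu^\gamma,
\]
then \eqref{main} has a unique global solution. With $(U,\Theta)(t,x,y,z)=(u,\theta)(t,x+ty,y,z)$, for all $t\ge0$,
\begin{subequations}\label{est}
\begin{align}
\|(U_{\neq},\Theta_{\neq})\|_{H^4}+\jb t\|U^2_{\neq}\|_{H^4}&\lesssim\epsilon\,e^{-\nu^{1/3}t/200},\label{esta}\\
\|(u_0,\theta_0)\|_{H^4}&\lesssim\epsilon,\label{estb}\\
\|(u_0^2,u_0^3,\theta_0)\|_{L^\infty}&\lesssim\epsilon\jb t^{-1/2}+\epsilon^2|\ln\nu|^4,\label{estc}\\
\|\nabla(u,\theta)\|_{L^\infty}&\lesssim\nu^{\gamma-1/3}.\label{estd}
\end{align}
\end{subequations}
Moreover, $\|(u,\theta)(t)\|_{W^{1,\infty}}\to0$ as $t\to\infty$.
\end{theorem}

In particular, $\mathrm{Ri}=\beta^2+o(1)$ uniformly in space and time. This fails for $\gamma<\frac13$.

\begin{theorem}\label{thm2}
Let $\beta>\frac12$, $\gamma<\frac13$, $s\ge0$ and $\frac14<\varrho<\beta^2$. For all small $\nu$ there are a time $T\le\nu^{-1/3}$ and a divergence-free Schwartz datum with
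\[
\theta_{in}=0,\qquad u_{0,in}=0,\qquad\|u_{in}\|_{H^s}\le\nu^\gamma,
\]
such that the solution of \eqref{main} is smooth on $[0,T]$ and, as $\nu\to0$,
\[
\inf_{\T\times\R^2}\mathrm{Ri}(T)\to\varrho,\qquad\|\partial_yu^3(T)\|_{L^\infty}\to(\beta^2/\varrho-1)^{1/2}.
\]
\end{theorem}

\begin{remark}
Theorem \ref{thm1} uses the same type of norm as \cite{CZ26}, and the two theorems answer the two questions above for $\beta>\frac12$ and equal diffusivities. Our $s$ tends to infinity as $\gamma\to\frac13$. We do not treat the endpoint $\gamma=\frac13$, the range $\beta\le\frac12$ or unequal diffusivities, and we do not claim the linear damping rate $\jb t^{-3/2}$ of \cite{CD23}.
\end{remark}

\begin{remark}
As with the lift-up effect, the instability in Theorem \ref{thm2} is an order-one change of the underlying shear. We do not describe the flow after time $T$. The mechanism is the sliding of horizontal layers over one another, proposed on physical grounds by Lilly \cite{L83}. The data have Fourier support in a fixed compact set, so even analyticity does not lower the threshold.
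\end{remark}

\noindent\textbf{Main idea of proof:} Up to times slightly beyond $\nu^{-1/3}$, we expand the solution in powers of $\epsilon\nu^{-1/3}$. This gives an approximate solution with error $O(\nu^M)$ for any $M$. As in Grenier's scheme \cite{G00}, it then suffices to bound the linearized flow around it by \emph{some} negative power of $\nu$.

The approximate solution has vertical shear $e_1+O(\epsilon t)$. Treating the correction as an error costs $\int\epsilon t\,dt\approx\epsilon\nu^{-2/3}$, which explains the exponent $\frac23$. We keep the correction in the principal part. Howard \cite{H61} proved spectral stability of a steady inviscid shear flow $\mathcal U(y)$ by dividing the vertical velocity by $(\mathcal U-c)^{1/2}$. We replace $\mathcal U-c$ by the transport--diffusion operator $W$ of the background. Let $A$ be the velocity gradient. Then $W-A$ preserves divergence-free fields and $W+A^T$ preserves gradients. We apply $(W-A)^{-1/2}$ to the velocity and $(W+A^T)^{-1/2}$ to the momentum equation. This turns the shear $S$ into a rotation and lowers the squared buoyancy frequency by $|S|^2/4$. The new system has a positive energy as long as $\mathrm{Ri}>\frac14$. The viscous commutators lose a horizontal derivative, which we recover by an elliptic estimate.

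The zero mode must be controlled for much longer. Viscosity confines it to frequencies below $\nu^{-1/6}$. There we estimate its space-time Fourier transform pointwise, in the spirit of \cite{LJS97}. The null form $\xi_1\wedge\xi_2$ of the nonlinearity, exploited differently in \cite{JW24}, is up to radial factors the Jacobian of the map from $\xi_1$ to the directions of $\xi_1$ and $\xi_2$. This gives a bilinear estimate that loses only logarithms and two derivatives. The two derivatives cost $\nu^{-1/3}$.

\section{Preliminary}
\subsection{Notation}
We write $\jb r=(1+|r|^2)^{1/2}$, $u^h=(u^1,u^3)$, $\nabla_h=(\partial_x,\partial_z)$ and
\[
D_t=\partial_t+y\partial_x,\qquad\Gamma=(\partial_x,\partial_y+t\partial_x,\partial_z),\qquad\ell=|\ln\nu|,\qquad R=\nu^{-\delta}.
\]
The fields $\Gamma$ commute with $D_t$. The \emph{profile frequencies} $(k,\eta,l)$ of $g$ are the frequencies of $g(t,x+ty,y,z)$. The Leray projection is $\mathbb P$.

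Implicit constants may depend on all fixed parameters, but not on $\nu$ or on time, and $\nu$ is always small in terms of these parameters. In $R^C$ the exponent is an absolute constant. We fix an absolute constant $C_*$ much larger than all such exponents. The small number $\delta>0$ is chosen below.

\subsection{Reformulation of the system}
With $\zeta=\theta/\beta$ and $f=(u,\zeta)$, the system \eqref{main} becomes
\begin{equation}\label{sys}
(D_t-\nu\Delta)f+\mathcal Af+(\nabla p,0)=-u\cdot\nabla f,\qquad\mathcal Af=(u^2,\beta^2\zeta,0,-u^2),\qquad\nabla\cdot u=0.
\end{equation}
By the standard local theory, $H^N$ solutions are unique, are smooth for $t>0$, and continue as long as their $H^N$ norm is bounded.

As in \cite{CDW24,CZ26}, we split the zero mode into $Z=(u_0^2,u_0^3,\beta\zeta_0)$ and $V=u_0^1+\zeta_0$. They solve
\begin{equation}\label{zero}
(\partial_t-\nu\Delta+\mathcal G)Z=\mathbb P(\cF^Z-u_0\cdot\nabla Z),\qquad(\partial_t-\nu\Delta)V=\cF^V-u_0\cdot\nabla V.
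\end{equation}
Here $\mathcal G$ is skew-adjoint, $u_0\cdot\nabla$ involves only $Z$, and $\cF^Z,\cF^V$ are the corresponding combinations of
\[
\cF=-\partial_y(u^2_{\neq}f_{\neq})_0-\partial_z(u^3_{\neq}f_{\neq})_0 .
\]
Let $\xi=(\eta,l)=|\xi|(\sin\phi,\cos\phi)$ and $(\hat u_0^2,\hat u_0^3)=\varphi\,(\cos\phi,-\sin\phi)$. Under $e^{-t\mathcal G}$, the quantities $\varphi\pm i\beta\hat\zeta_0$ oscillate with frequencies $\pm\beta\cos\phi$. Hence
\begin{equation}\label{group}
e^{-t\mathcal G}\mathbb P=\sum_\pm h_\pm(\phi)e^{\pm it\beta\cos\phi}.
\end{equation}
The entries of $h_\pm$ are trigonometric polynomials, and those acting on $u^3$ contain the factor $\sin\phi$.

\subsection{The approximate solution}
Suppose that
\begin{equation}\label{par}
R\le T\le R\nu^{-1/3},\qquad1\le\Lambda\le T^{1/4},\qquad\nu\le\epsilon\le R^{-C_*}T^{-1}.
\end{equation}
The parameter $\Lambda$ equals $1$ except in the proof of Theorem \ref{thm2}. Set $|f|_\Lambda=|(u^1,u^2,u^3/\Lambda,\zeta)|$, and let $\|f\|_\Lambda$ be its $L^2$ norm. Take a divergence-free datum $f_1(0)$ with frequencies $|k|,|\eta|,\Lambda|l|\le R$ and
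\[
\|f_1(0)\|_\Lambda+\|f_{1,0}(0)\|_{L^1\cap L^2}\lesssim\epsilon.
\]
Let $f_1$ solve \eqref{sys} with zero right-hand side. For $j\ge2$, let $f_j=(u_j,\zeta_j)$ solve it with zero datum and right-hand side $-\mathcal N_j$, where $\mathcal N_j=\sum_{i+i'=j}u_i\cdot\nabla f_{i'}$. The profile frequencies of $f_j$ satisfy $|k|,|\eta|,\Lambda|l|\le jR$. We denote the two parts of its zero mode by $Z_j$ and $V_j$.

\begin{proposition}\label{app}
There is an absolute constant $C_0$ such that, with $\epsilon_j=R^{-C_0}T^{-1}(\epsilon TR^{2C_0})^j$, for each $j\ge1$ and $t\le T$,
\[
e^{\nu^{1/3}t}\|f_{j,\neq}\|_\Lambda+\|f_{j,0}\|_{L^2}+\jb t^{1/2}\|(Z_j,\partial_tZ_j)\|_{L^\infty}\lesssim\epsilon_j .
\]
\end{proposition}

This is proved in Section \ref{s4}. The sum $\bar f=\sum_{j\le n}f_j$ satisfies
\begin{equation}\label{bar}
\bar L\bar f+\mathcal A\bar f+(\nabla\bar p,0)=\mathcal R,\qquad\bar L=D_t+\bar u\cdot\nabla-\nu\Delta,
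\end{equation}
where $\mathcal R$ is the sum of the terms $u_i\cdot\nabla f_{i'}$ with $i,i'\le n<i+i'$. Note that $\epsilon_j\le R^{-j}$. Given $N,M\ge50$, we can therefore fix $n$ so that
\begin{equation}\label{res}
\|\mathcal R\|_{H^N}\le\nu^{2M},\qquad\|\bar f\|_{H^N}+e^{\nu^{1/3}t}\|\bar f_{\neq}\|_{H^N}\le\nu^{-N}\qquad\text{on }[0,T].
\end{equation}

\subsection{Bootstrap argument}\label{sboot}
For Theorem \ref{thm1} we take
\[
\delta=\frac{\gamma-1/3}{C_*+1},\qquad T=R\nu^{-1/3},\qquad\Lambda=1,\qquad N=\lceil100/\delta\rceil,\qquad\lambda_*=\frac{\nu^{1/3}}{100}.
\]
The number $M\ge10N$ is fixed in Section \ref{s6}. Let $f_1(0)$ be a smooth truncation of $f(0)$ to frequencies at most $R$. Choose $s$ so large that $\|f(0)-f_1(0)\|_{H^N}\le\nu^{2M}$. Put $T_1=M\ell\nu^{-1/3}\le T$.

\textbf{Bootstrap hypotheses:} on an interval $[0,T^*]$,
\begin{subequations}\label{bh}
\begin{align}
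\|f-\bar f\|_{H^N}&\le2\nu^M&&\text{for }t\le T_1,\label{bh1}\\
\|f_{\neq}\|_{H^N}&\le2\nu^{M/2}e^{-\lambda_*(t-T_1)}&&\text{for }t\ge T_1.\label{bh2}
\end{align}
\end{subequations}

\begin{proposition}\label{boot}
If $M$ is large enough, then \eqref{bh} implies the same bounds without the factor $2$, and $\|f\|_{H^N}$ is bounded independently of $T^*$. Hence the solution is global and \eqref{bh} holds for all time.
\end{proposition}

We first record what \eqref{bh} says about the nonzero modes.

\begin{lemma}\label{cons}
Under \eqref{bh}, for $1\le j\le N$,
\begin{align}
\|\Gamma^{\le50}(f_{\neq},\jb tu^2_{\neq})\|_{L^2}+R^{-j}\|\Gamma^{\le j}f_{\neq}\|_{L^2}&\lesssim\epsilon e^{-\lambda_*t/2},\label{c1}\\
\|\cF\|_{W^{40,1}\cap H^{40}}+R^{-j}\|\cF\|_{H^{j-1}}&\lesssim\epsilon^2e^{-\lambda_*t}.\label{c2}
\end{align}
\end{lemma}
\begin{proof}
The term $f_1$ satisfies \eqref{c1} by Lemma \ref{lin} below, which loses a fixed number of derivatives. The terms $f_i$ with $i\ge2$ satisfy it by Proposition \ref{app} and \eqref{l1}, since $R^C\epsilon_i\le\epsilon$. The remainder is $f-\bar f$ before $T_1$ and $f_{\neq}$ afterwards. It is at most $\nu^{M/3}e^{-\lambda_*t}$ in $H^N$, and each $\Gamma$ costs a factor $\jb t$. This proves \eqref{c1}. Since $\nabla g_0=(\Gamma g)_0$, the product rule gives \eqref{c2}.
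\end{proof}

\section{Estimates on zero mode}\label{s3}
This section proves the following bounds.

\begin{proposition}\label{pz}
Under \eqref{bh}, on $[0,T^*]$,
\[
\|f_0\|_{H^{15}}\lesssim\epsilon,\qquad\|f_0\|_{H^N}\le\nu^{-N},\qquad\|(Z,\partial_tZ)\|_{W^{10,\infty}}\lesssim\epsilon\jb t^{-1/2}+\epsilon^2\ell^4 .
\]
If $T^*=\infty$, then $\|f_0(t)\|_{W^{1,\infty}}\to0$.
\end{proposition}

\subsection{Dispersive and Strichartz estimates}
The two decay rates below go back to \cite{EW15} and \cite{LSWZ25}, respectively. A proof of the lemma is in the appendix.

\begin{lemma}\label{disp}
Let $h$ have bounded variation on the circle. Viewing functions of $\phi$ as Fourier multipliers, we have for $t\in\R$
\begin{equation}\label{d1}
\jb t^{1/2}\|he^{it\beta\cos\phi}g\|_{L^\infty}+\jb t\|h\sin\phi\,e^{it\beta\cos\phi}g\|_{L^\infty}\lesssim\|g\|_{W^{4,1}} .
\end{equation}
For $T'\ge2$,
\begin{equation}\label{d2}
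\|e^{\pm it\beta\cos\phi}g\|_{L^2(0,T';L^\infty)}\lesssim\ln T'\,\|\jb\xi^4\hat g\|_{L^\infty}.
\end{equation}
\end{lemma}

A factor $e^{\nu t\Delta}$ may be added to these bounds, since it is a contraction on $L^\infty$.

Put $K=\nu^{-1/6}$ and $T_2=\nu^{-17}$. We argue by continuity on intervals $[0,t_1]$ with $t_1\le\min\{T^*,T_2\}$, assuming that
\begin{equation}\label{zb}
\|\nabla Z\|_{L^2L^\infty}\le\epsilon R,\qquad\|\nabla V\|_{L^2L^\infty}\le\nu^{-9}.
\end{equation}

\subsection{Energy estimates at high frequencies}
Let $E_j(g)=\|\nabla^jg\|_{L^\infty L^2}+\nu^{1/2}\|\nabla^{j+1}g\|_{L^2L^2}$. By \eqref{c2}, $E_0(Z,V)\lesssim\epsilon$. For $1\le j\le N$ we use
\[
\|[\nabla^j,u_0\cdot\nabla]g\|_{L^2}\lesssim\|\nabla Z\|_{L^\infty}\|\nabla^jg\|_{L^2}+\|\nabla g\|_{L^\infty}\|\nabla^jZ\|_{L^2}
\]
and $\|\nabla^jg\|_{L^2L^2}\le\nu^{-1/2}E_{j-1}(g)$. Since $\epsilon R\nu^{-1/2}\le K/R$, the energy estimate for \eqref{zero} gives
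\begin{align*}
E_j(Z)&\lesssim\nu^{-1/2}R^j+(K/R)E_{j-1}(Z),\\
E_j(V)&\lesssim\nu^{-1/2}R^j+(K/R)E_{j-1}(V)+\nu^{-19/2}E_{j-1}(Z).
\end{align*}
As $R\le K/R$, induction yields
\begin{equation}\label{hi}
E_j(Z,V)\lesssim\nu^{-10}(K/R)^j,\qquad j\le N.
\end{equation}
Let $P_K$ be the projection onto $|\xi|\le K$. Since $R^{-N}\le\nu^{100}$, we obtain
\begin{equation}\label{tail}
\|f_0\|_{H^N}\le\nu^{-N},\qquad\|f_0\|_{H^{42}}\lesssim\nu^{-17},\qquad\|(1-P_K)f_0\|_{H^{42}}\le\nu^{80}.
\end{equation}

\subsection{Pointwise estimates at low frequencies}
On $[0,t_1]$, the pair $P_K(Z,V)$ solves the Galerkin truncation of \eqref{zero} with force $P_K\cF+\cF'$. By \eqref{tail}, $|\hat\cF'|\le\nu^{60}\jb\xi^{-40}$. Extend the force by zero to $t>t_1$. Put $\varkappa=1/T_2$, and multiply the quadratic terms by $\chi(\varkappa t)$, where $\chi\in C_c^\infty$ equals $1$ on $[0,1]$. We solve this truncated system on $[0,\infty)$ by a contraction. By uniqueness for ordinary differential equations in $L^2$, its solution agrees with $P_K(Z,V)$ on $[0,t_1]$.

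Set $g^\dagger(\tau,\xi)=\int_0^\infty e^{-(\varkappa+i\tau)t}\hat g(t,\xi)\,dt$ and
\[
m_0=(|\tau^2-\beta^2|+\varkappa)^{-1/2},\qquad m_Z=\sum_\pm\frac1{|\tau\pm\beta\cos\phi|+\varkappa},\qquad m_V=\frac{1+m_0}{|\tau|+\varkappa}.
\]
For pairs with frequencies $|\xi|\le K$ and divergence-free velocity, we use the norm
\[
\|(Z,V)\|_{\mathfrak X}=\sup_{\tau,\xi}\,\jb\xi^{40}\Big(\frac{|Z^\dagger|}{m_Z}+\frac{|V^\dagger|}{m_V}\Big).
\]
Let $(Z^L,V^L)$ solve the truncated system without its quadratic terms. By \eqref{group} and \eqref{c2}, its norm is $\lesssim\epsilon$.

\begin{lemma}\label{bil}
Suppose that $(Z,V)$ and $(Z',V')$ have norm at most $1$, and let $u'$ be the velocity in $Z'$. Then
\[
|(\chi\,u'\cdot\nabla Z)^\dagger|+(1+m_0)^{-1}|(\chi\,u'\cdot\nabla V)^\dagger|\lesssim\ell^3\jb\tau^{-1/2}\jb\xi^{-38}.
\]
\end{lemma}
\begin{proof}
The transform of $\chi g_1g_2$ is a multiple of $g_1^\dagger*g_2^\dagger$, convolved in $\tau$ with the Fourier transform of $e^{\varkappa t}\chi(\varkappa t)$. The latter is an $L^1$-normalized Schwartz function at scale $\varkappa$, and it preserves the claimed bounds. So it suffices to estimate $g_1^\dagger*g_2^\dagger$. The substitution $r=\beta\cos\phi$ gives
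\begin{equation}\label{ang}
\int_0^{2\pi}m_Z\,d\phi\lesssim\ell\,m_0(\tau),\qquad\int_0^{2\pi}m_0(\tau-\beta\cos\phi)\,d\phi\lesssim\ell .
\end{equation}

Write $\xi=\xi_1+\xi_2$, where $\xi_i$ has length $\rho_i$ and angle $\phi_i$. Since $u'$ is divergence free, $|\hat u'(\xi_1)\cdot\xi_2|=\rho_2|\sin(\phi_1-\phi_2)|\,|\hat u'(\xi_1)|$. For fixed $\xi\ne0$, the map $\xi_1\mapsto(\phi_1,\phi_2)$ is injective off the line $\R\xi$, and
\[
\rho_2|\sin(\phi_1-\phi_2)|\,d\xi_1=\rho_1\rho_2^2\,d\phi_1d\phi_2 .
\]
Also $\rho_1\rho_2^2\jb{\xi_1}^{-40}\jb{\xi_2}^{-40}\lesssim\jb\xi^{-38}$. After the convolution in $\tau$, the first term is therefore bounded by
\[
\jb\xi^{-38}\sum_{\pm,\pm}\iint\frac{(\ell+\ln\jb\tau)\,d\phi_1d\phi_2}{|\tau\pm\beta\cos\phi_1\pm\beta\cos\phi_2|+\varkappa}\lesssim\ell^3\jb\tau^{-1/2}\jb\xi^{-38}.
\]
The last step uses \eqref{ang} if $|\tau|\le4\beta$ and is immediate otherwise.

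For the second term, use polar coordinates in $\xi_1$ and
\[
\rho_1\rho_2\jb{\xi_1}^{-40}\jb{\xi_2}^{-40}\le\jb{\rho_1}^{-39}\jb{\rho_1-|\xi|}^{-39}.
\]
Integration in $\phi_1$ and $\rho_1$ gives the bound $\ell\jb\xi^{-39}\,m_0*m_V$. Since $m_V\lesssim m_0+(|\tau|+\varkappa)^{-1}$, we have $m_0*m_V\lesssim\ell(1+m_0)\jb\tau^{-1/2}$.
\end{proof}

The Duhamel operator multiplies the two transforms by $O(m_Z)$ and $O((|\tau|+\varkappa)^{-1})$. So the bilinear map has norm $\lesssim\ell^3K^2$ on $\mathfrak X$. As $\epsilon\ell^3K^2=\ell^3\nu^{\gamma-1/3}\ll1$, there is a fixed point $(Z^L+Z^{NL},V^L+V^{NL})$ of norm $\lesssim\epsilon$. Lemma \ref{bil} then gives
\begin{equation}\label{nl}
\frac{|(Z^{NL})^\dagger|}{m_Z}+\frac{|(V^{NL})^\dagger|}{m_V}\lesssim\epsilon^2\ell^3\jb\tau^{-1/2}\jb\xi^{-38}.
\end{equation}
Integrating in $\tau$, and using Duhamel's formula for the linear part, we find for $t\le T_2$
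\begin{equation}\label{pw}
|(\hat Z^{NL},\hat V^{NL})|\lesssim\epsilon^2\ell^4\jb\xi^{-38},\qquad|(\hat Z^L,\hat V^L)|\lesssim\epsilon\jb\xi^{-40}.
\end{equation}
Thus $\|f_0\|_{H^{30}}\lesssim\epsilon$ and $\|\nabla V\|_{L^2L^\infty}\lesssim\epsilon T_2^{1/2}$.

Next, split $(Z^{NL})^\dagger$ according to the two terms of $m_Z$ and shift $\tau$. By \eqref{nl},
\[
e^{-\varkappa t}Z^{NL}=\sum_\pm\int_\R e^{it\tau}e^{\pm it\beta\cos\phi}g^\pm_\tau\,d\tau,\qquad|\hat g_\tau^\pm|\lesssim\frac{\epsilon^2\ell^3\jb\xi^{-38}}{\jb\tau^{1/2}(|\tau|+\varkappa)}.
\]
Apply \eqref{d2} and Minkowski's inequality to this formula and to Duhamel's formula for $Z^L$. With \eqref{tail}, this gives $\|\nabla Z\|_{L^2L^\infty}\lesssim\epsilon\ell$. Both bounds in \eqref{zb} are improved, so they hold up to $\min\{T^*,T_2\}$.

Dropping $P_K$ and $\cF'$ from the formula for $Z^L$ changes $Z^L$ and $\mathcal GZ^L$ by $O(\nu^4)$ in $W^{10,\infty}$. Hence \eqref{d1}, \eqref{c2} and \eqref{pw} give
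\[
\|(Z,\mathcal GZ)\|_{W^{10,\infty}}\lesssim\epsilon\jb t^{-1/2}+\epsilon^2\int_0^t\frac{e^{-\lambda_*\tau}\,d\tau}{\jb{t-\tau}^{1/2}}+\epsilon^2\ell^4\lesssim\epsilon\jb t^{-1/2}+\epsilon^2\ell^4 .
\]
The remaining terms of $\partial_tZ$ in \eqref{zero} are $O(\epsilon^2)$ in $H^{12}$.

\subsection{Large times}
Suppose that $T^*>T_2$. Since $E_0\lesssim1$, there is $t_*\in[T_2/2,T_2]$ with $\|\nabla f_0(t_*)\|_{L^2}\lesssim\nu^8$. Nash's inequality $\|g\|_{L^2}^2\lesssim\|\hat g\|_{L^\infty}\|\nabla g\|_{L^2}$, with \eqref{pw} and \eqref{tail}, gives $\|f_0(t_*)\|_{L^2}\lesssim\nu^4$. Interpolation with $H^{30}$ gives $\|f_0(t_*)\|_{H^{15}}\lesssim\nu^2$. The pair $g=(Z,V)$ satisfies
\[
\tfrac{d}{dt}\|g\|_{H^{15}}^2+2\nu\|\nabla g\|_{H^{15}}^2\lesssim\|g\|_{H^{15}}\big(\|\nabla g\|_{H^{15}}^2+\|\cF\|_{H^{15}}\big).
\]
Hence $\|g\|_{L^\infty H^{15}}+\nu^{1/2}\|\nabla g\|_{L^2H^{15}}\lesssim\nu^2\le\epsilon^2$ on $[t_*,T^*]$. So \eqref{zb}, and with it \eqref{hi}, holds on all of $[0,T^*]$, and the three bounds of Proposition \ref{pz} follow.

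If $T^*=\infty$, then $\|\nabla g\|_{H^{12}}$ is square integrable and Lipschitz in $t$, so it tends to zero. Interpolation gives $\|g\|_{W^{1,\infty}}\to0$. This proves Proposition \ref{pz}.

\section{Estimates on the approximate solution}\label{s4}
\subsection{The linear flow of nonzero modes}
Fix a profile frequency with $k\neq0$, and put
\[
m=\eta-kt,\qquad P=k^2+m^2+l^2,\qquad\kappa=\jb{(k,\eta,\Lambda l)}.
\]
The linear part of \eqref{sys} reads $\partial_t\hat f=(\mathcal B(t)-\nu P)\hat f$. Let $\mathcal U(t,\tau)$ be the Leray projection at time $\tau$, followed by this flow from $\tau$ to $t$.

\begin{lemma}\label{lin}
For $\hat f$ divergence free at time $t$, any vector $F$, and $0\le\tau\le t$,
\begin{align}
|\hat u^2|+|\mathcal B(t)\hat f|_\Lambda&\lesssim\kappa^C\jb t^{-1}|\hat f|_\Lambda,\label{l1}\\
|\mathcal U(t,\tau)F|_\Lambda+\frac{|\partial_\tau\mathcal U(t,\tau)F|_\Lambda}{\jb\tau^{-1}+\nu\jb\tau^2}&\lesssim\kappa^Ce^{-2\nu^{1/3}(t-\tau)}|F|_\Lambda .\label{l2}
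\end{align}
\end{lemma}
\begin{proof}
We have $P^{1/2}\gtrsim\jb t/\kappa$, $m\hat u^2=-k\hat u^1-l\hat u^3$ and $P\hat p=2ik\hat u^2+i\beta^2m\hat\zeta$. When $\nu=0$,
\[
\partial_t(P\hat u^2)=-\beta^2(k^2+l^2)\hat\zeta,\qquad\partial_t\hat\zeta=\hat u^2,\qquad\partial_t(\hat u^1+\hat\zeta,\hat u^3)=-i(k,l)\hat p .
\]
This gives \eqref{l1}.

The energy $E=P|\hat u^2|^2+\beta^2(k^2+l^2)|\hat\zeta|^2\lesssim\kappa^2|\hat f|_\Lambda^2$ satisfies $\partial_tE=-|\hat u^2|^2\partial_tP$. It can grow only while $P$ decreases, and then $\partial_t(PE)\le0$ and $1\le P\le\kappa^2$. So $E(t)\le\kappa^2E(\tau)$. The potential vorticity $\omega=l(\hat u^1+\hat\zeta)-k\hat u^3$ is constant, and
\[
(k^2+l^2)\,\hat u^h=-m\hat u^2\,(k,l)+(\omega-l\hat\zeta)(l,-k).
\]
As $|l|\le\kappa/\Lambda$, the inviscid flow has norm $\lesssim\kappa^C$ for $|\cdot|_\Lambda$. The entries of $\mathbb P$ that send $u^3$ to other components contain the factor $l$. Hence $\mathbb P$ and $\jb\tau\partial_\tau\mathbb P$ also have norm $\lesssim\kappa^C$. Viscosity contributes the factor $\exp(-\nu\int_\tau^tP)\le e^{-\nu(t-\tau)^3/12}$. Finally, $\partial_\tau\mathcal U=\mathcal U(\partial_\tau\mathbb P-\mathcal B\mathbb P+\nu P)$. This proves \eqref{l2}.
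\end{proof}

\subsection{Proof of Proposition \ref{app}}
We use induction on $j$, and the exponents $C$ below do not depend on $C_0$. The case $j=1$ follows from Lemmas \ref{disp} and \ref{lin} and Bernstein's inequality.

Let $j\ge2$. For $i+i'=j$ we have $\epsilon_i\epsilon_{i'}=\mathfrak e:=R^{-C_0}T^{-1}\epsilon_j$. So it suffices to prove the bound with $R^CT\mathfrak e$ in place of $\epsilon_j$. Write
\[
\mathcal N_j=\mathcal N_j'+\sum_{i+i'=j}u^2_{i,0}\,\partial_yf_{i',\neq}.
\]
In $\mathcal N_j'$, each $\partial_y$ either falls on a zero mode or is multiplied by some $u^2_{i,\neq}$, which obeys \eqref{l1}. In $u_i^3\partial_z$ the factors $\Lambda$ cancel. Hence
\begin{equation}\label{good}
e^{\nu^{1/3}t}\|\mathcal N'_{j,\neq}\|_\Lambda+\big\||\mathcal N_{j,0}|_\Lambda\big\|_{L^1\cap L^\infty}\lesssim R^C\mathfrak e .
\end{equation}

\emph{Zero mode.} The function $V_j$ solves a heat equation, so $\|V_j\|_{L^2}\lesssim R^CT\mathfrak e$. By \eqref{group} and \eqref{d1},
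\[
\|(Z_j,\mathcal GZ_j)\|_{L^\infty}\lesssim R^C\mathfrak e\int_0^t\big(\jb\tau^{-1/2}+\Lambda\jb\tau^{-1}\big)d\tau\lesssim R^CT^{1/2}\mathfrak e .
\]
The equation gives the same bound for $\partial_tZ_j$. Moreover,
\[
\|Z_j\|_{L^2}^2\lesssim\int_0^t\|\mathcal N_{j,0}\|_{L^1}\|Z_j\|_{L^\infty}\,d\tau\lesssim R^C\Lambda T^{3/2}\mathfrak e^2\le R^C(T\mathfrak e)^2 .
\]

\emph{Nonzero modes.} By \eqref{l2} and \eqref{good}, only the terms $\int_0^t\mathcal U(t,\tau)[u^2_{i,0}\partial_yf_{i',\neq}]\,d\tau$ remain. Substitute
\[
u^2_{i,0}=\partial_\tau\zeta_{i,0}-\nu\Delta\zeta_{i,0}+\mathcal N^\zeta_{i,0},
\]
with $\mathcal N_1=0$. The last two terms are $\lesssim R^C\epsilon_i/T$ in $L^\infty$, which compensates for $\partial_y$. In the first we integrate by parts in $\tau$.

By \eqref{l1}, $\nu T^3\le R^3$ and the induction hypothesis,
\[
\|D_\tau f_{i',\neq}\|_\Lambda\lesssim R^C\epsilon_{i'}\big(\jb\tau^{-1}+\jb\tau^{1/2}T^{-1}\big)e^{-\nu^{1/3}\tau}.
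\]
Since $D_\tau\partial_y=\partial_yD_\tau-\partial_x$ and $\|\zeta_{i,0}\|_{L^\infty}\lesssim\epsilon_i\jb\tau^{-1/2}$, it follows that
\[
\jb\tau^{-1/2}\|\zeta_{i,0}\partial_yf_{i',\neq}\|_\Lambda+\|\zeta_{i,0}D_\tau\partial_yf_{i',\neq}\|_\Lambda\lesssim R^C\mathfrak e\,e^{-\nu^{1/3}\tau}.
\]
By \eqref{l2}, the boundary terms and both integrals are $\lesssim R^CT\mathfrak e\,e^{-\nu^{1/3}t}$. This completes the induction.

\section{Energy estimates under the Miles--Howard condition}\label{s5}
This section is independent of the previous ones. Let $I=(t_0,t_1)$ be a bounded interval and $\nu\le\lambda\le1$. We write $\|\cdot\|$ and $\jb{\cdot,\cdot}$ for the norm and inner product of $L^2(I\times\T\times\R^2)$.

We are given a vector field $b$, a function $\sigma$ and a $4\times4$ matrix $B$. We assume that $b-ye_1$, $\sigma$ and $B$ are smooth, with all derivatives in space bounded. Put
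\begin{gather*}
L=\partial_t+b\cdot\nabla-\nu\Delta,\qquad S=\partial_yb^h,\\
\nn=(\nu/\lambda)^{1/2}\nabla,\qquad X=(\nu/\lambda^3)^{1/2}\nabla_h,\qquad Y=(\nu/\lambda)^{1/2}\partial_y,\qquad\sD=(X,Y).
\end{gather*}
Thus the components of $\nn$ are $\lambda X$ and $Y$. Coefficients are measured by
\[
|a|_1=\|(a,\lambda^{-1}La,\nn a,\nn^2a)\|_{L^\infty},\qquad|a|_{1/2}=\inf_{a=a'+a''}\big(|a'|_1+\lambda^{-1/2}\|a''\|_{L^\infty}\big).
\]
We assume that
\begin{gather}
|S|+\sigma\le c_0^{-1},\qquad\varsigma:=\beta^2\sigma-\tfrac14|S|^2\ge c_0>0,\label{H1}\\
\Big|\Big(\frac{\nabla_hb^h}\lambda,\frac{\partial_yb^2}\lambda,\frac{\nabla_hb^2}{\lambda^2},B,\frac{L(S,\sigma)}\lambda\Big)\Big|_{1/2}+|\nn(S,\sigma)|_1+\|X(S,\sigma)\|_{L^\infty}\le\mu .\label{H2}
\end{gather}
There are two cases, corresponding to the time weights $e^{-\lambda t}$ and $e^{\lambda t}$.
\begin{itemize}
\item[(a)] $W=\lambda^{-1}L+1$.
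\item[(b)] $W=\lambda^{-1}L-1$ with $\lambda=\nu^{1/3}/100$. The coefficients do not depend on $x$, all unknowns have zero mean in $x$, and $\|\partial_y(b-ye_1,S,\sigma)\|_{L^\infty}\le\mu\lambda$.
\end{itemize}
In both cases $W$ acts on functions that vanish at $t_0$.

\begin{proposition}\label{how}
There is $c_1=c_1(c_0,\beta)>0$ such that the following holds if $\mu\ell\le c_1$. Let $f=(u,\zeta)$ and $G$ belong to $L^2(I;H^{10})$, with $f(t_0)=0$ and $\nabla\cdot u=0$. Suppose that
\begin{equation}\label{model}
\left\{\begin{aligned}
\lambda Wu^h+Su^2+\nabla_hp&=\lambda F^h,\\
\lambda Wu^2+\beta^2\zeta+\partial_yp&=\lambda F^2,\\
\lambda W\zeta-\sigma u^2&=\lambda F^\zeta,
\end{aligned}\right.\qquad F=Bf+G .
\end{equation}
Then $\|f\|\lesssim\ell\lambda^{-1/2}\|G\|$, with a constant depending only on $c_0$ and $\beta$.
\end{proposition}

\subsection{Resolvent estimates}
In case (a), let $\mathsf M=1$. In case (b), let $\mathsf M=\pi+\arctan(\nu^{1/3}m/k)$, where $(k,m)$ are the frequencies of $(x,y)$. This is the enhanced dissipation multiplier of \cite{BGM17,DWZ21}. We claim that
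\begin{equation}\label{acc}
\jb{\mathsf MWg,g}\gtrsim\|(g,\nn g)\|^2 .
\end{equation}
In case (a) this follows from $|\nabla\cdot b|\lesssim\mu\lambda$. In case (b),
\[
\jb{\mathsf M(D_t-\nu\Delta)g,g}\ge\big\langle(\tfrac12k\partial_m\mathsf M-\nu\mathsf M\Delta)g,g\big\rangle\ge25\lambda\|g\|^2+\tfrac\nu2\|\nabla g\|^2 .
\]
For each $k$, the multiplier $\partial_m\mathsf M$ has a kernel of $L^1_y$ norm at most $\nu^{1/3}$. Therefore
\begin{equation}\label{Mc}
\|[\mathsf M,a]\|\le\nu^{1/3}\|\partial_ya\|_{L^\infty}\qquad\text{if }\partial_xa=0 .
\end{equation}
So $b-ye_1$ contributes $O(\mu)\|(g,\nn g)\|^2$ to the left side of \eqref{acc}. As $\mathsf M<5$, the claim follows.

For $\tau\ge0$ let $J_\tau=(\tau+W)^{-1}$. By \eqref{acc},
\begin{equation}\label{rs}
\jb\tau\|J_\tau\|+\|WJ_\tau\|+\|\nn J_\tau\|+\|J_\tau\nn\|\lesssim1 .
\end{equation}
The first of these bounds allows us to use Balakrishnan's formulas \cite{B60}:
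\begin{equation}\label{bal}
W^{-1/2}=\frac1\pi\int_0^\infty J_\tau\frac{d\tau}{\sqrt\tau},\qquad(W^{-1/2})^2=W^{-1},\qquad\frac12W^{-3/2}=\frac1\pi\int_0^\infty J_\tau^2\frac{d\tau}{\sqrt\tau}.
\end{equation}
We write $\tilde g=W^{-1/2}g$. For a coefficient $a$,
\begin{equation}\label{com}
[W,a]g=\lambda^{-1}(La)g-2\nn a\cdot\nn g=(\lambda^{-1}La+2\nn\cdot\nn a)g-2\nn\cdot(g\nn a).
\end{equation}
Thus $[W,a]J_\tau$ and $J_\tau[W,a]$ have norm $\lesssim|a|_1$. If $a$ is a smooth function of $(S,\sigma)$, their norm is $\lesssim\mu$.

List horizontal components first, and define the rescaled velocity gradient and two matrix operators by
\[
A=\begin{pmatrix}\lambda^{-1}\nabla_hb^h&S\\ \lambda^{-2}\nabla_hb^2&\lambda^{-1}\partial_yb^2\end{pmatrix},\qquad\cT_1=W-A+\operatorname{tr}A,\qquad\cT_2=W+A^T .
\]
Direct differentiation gives
\begin{equation}\label{int}
\sD\cdot\cT_1g=(W+\operatorname{tr}A)\,\sD\cdot g,\qquad\cT_2\sD g=\sD Wg .
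\end{equation}

Each of these operators has the form
\[
\cT=W+\mathsf S+\mathsf a,\qquad\mathsf S(g_1,g_2)=(\Sigma g_2,0),\qquad\mathsf a_{12}=0,\qquad|\mathsf a|_{1/2}\lesssim\mu .
\]
For $\cT_1$, the block $g_1$ is horizontal and $\Sigma=-S$. For $\cT_2$, the block $g_1$ is vertical and $\Sigma=S^T$. Since $(\tau+W+\mathsf S)^{-1}=J_\tau-J_\tau\mathsf SJ_\tau$ and $\mathsf a$ is small, $\mathcal J_\tau=(\tau+\cT)^{-1}$ exists and is bounded uniformly in $\tau$. The resolvent identity gives $\|\mathcal J_\tau g\|\approx\|J_\tau g\|$.

We define $\cT^{-1/2}$ by the first formula in \eqref{bal}. By \eqref{int}, $\cT_1^{-1/2}$ preserves the condition $\sD\cdot g=0$, and
\begin{equation}\label{grad}
(\tau+\cT_2)^{-1}\sD=\sD J_\tau,\qquad\cT_2^{-1/2}\sD g=\sD\tilde g,\qquad\|\sD W^{-1}g\|\approx\|W^{-1}\sD g\|.
\end{equation}
The first two identities extend by density to all gradients that lie in $L^2$.

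We use three further norms:
\begin{gather*}
\|g\|_\sharp=\sup_{\tau\ge0}\jb\tau^{1/2}\|J_\tau g\|,\qquad\|g\|_\cK=\|(g,\nn g,W^{-1}Xg)\|,\\
\|g\|_\cZ=\inf_{g=g'+g''}\big(\|g'\|_\cK+\|Wg''\|\big).
\end{gather*}
Note that $\|(g,\nn g)\|\lesssim\|g\|_\cZ$. The factor $\ell$ below always comes from
\begin{equation}\label{log}
\int_0^\infty\min\{\jb\tau^{-1/2},\lambda^{-2}\jb\tau^{-1}\}\frac{d\tau}{\sqrt\tau}\lesssim\ell .
\end{equation}

\begin{lemma}\label{calc}
We have
\begin{gather}
\|g\|_\sharp\lesssim\|\tilde g\|\lesssim\ell\big(\|g\|_\sharp+\lambda^2\|g\|\big),\label{k1}\\
\|ag\|_\sharp\lesssim|a|_1\|g\|_\sharp,\qquad\|ag\|_\sharp\lesssim|a|_{1/2}\big(\|g\|_\sharp+\lambda^{1/2}\|g\|\big),\label{k2}\\
\jb\tau\|J_\tau g\|_\cZ\lesssim\|g\|_\cZ,\qquad\jb\tau^{1/2}\|J_\tau g\|_\cZ+\|\nn g\|_\sharp\lesssim\|\tilde g\|_\cZ .\label{k3}
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{bal},
\begin{equation}\label{half}
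J_\tau g=\frac1\pi\int_0^\infty WJ_\tau J_{\tau'}\tilde g\,\frac{d\tau'}{\sqrt{\tau'}},\qquad\|WJ_\tau J_{\tau'}\|\lesssim\jb{\tau+\tau'}^{-1}.
\end{equation}
This gives the first half of \eqref{k1}, and \eqref{log} gives the second. The identity $J_\tau a=aJ_\tau-J_\tau[W,a]J_\tau$ and the bound $\|\cdot\|_\sharp\lesssim\|\cdot\|$ give \eqref{k2}.

It is enough to prove the first bound in \eqref{k3} for $\cK$. By \eqref{grad}, $\|\sD W^{-1}J_\tau g\|\lesssim\jb\tau^{-1}\|g\|_\cK$. Since $J_\tau=W^{-1}(1-\tau J_\tau)$, also $\|\sD J_\tau g\|\lesssim\|g\|_\cK$. The bound now follows from
\[
\nn J_\tau=J_\tau\nn-J_\tau[\nn,W]J_\tau,\qquad[\nn,W]=e_2\,S\cdot X+O(\mu)\nn .
\]
Consequently \eqref{half} holds in $\cZ$, which bounds $\jb\tau^{1/2}\|J_\tau g\|_\cZ$.

Finally, $J_\tau\nn g=J_\tau\nn(\tau+W)h$ with $h=J_\tau g$. For any $h$, the right side has norm $\lesssim\|Wh\|$ by \eqref{rs}. It also equals $\nn h+J_\tau[\nn,W]h$, which has norm $\lesssim\|h\|_\cK$ because $J_\tau SW$ is bounded. So $\|J_\tau\nn g\|\lesssim\|J_\tau g\|_\cZ$.
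\end{proof}

The next lemma computes $\cT^{-1/2}$ up to a small error.

\begin{lemma}\label{root}
For $g=(g_1,g_2)$, define $e=(e_1,e_2)$ by
\[
\cT^{-1/2}g=W^{-1/2}g-\tfrac12\mathsf SW^{-3/2}g+e .
\]
\begin{itemize}
\item[(i)] Suppose that $g_2=W\varphi+F$, and put $\mathsf n=\|(g_1,F)\|_\sharp+\|\tilde\varphi\|_\cZ+\lambda^{1/2}\|\varphi\|+\lambda^2\|g\|$. Then
\[
\|We_1\|+\|e_2\|\lesssim\mu\ell\,\mathsf n,\qquad\|We_2\|\lesssim\mu\ell\,(\mathsf n+\|g_2\|_\sharp).
\]
\item[(ii)] If $g=(W\varphi,0)$, then $\|e\|\lesssim\mu\ell\,(\|\varphi\|_\sharp+\lambda^{1/2}\|\varphi\|+\lambda^2\|g\|)$.
\end{itemize}
\end{lemma}
\begin{proof}
Applying $\tau+\cT$ and using $\mathsf S^2=0$, one checks that
\[
\mathcal J_\tau g=J_\tau g-\mathsf SJ_\tau^2g+\mathcal J_\tau h,\qquad h=([W,\mathsf S]+\mathsf a\mathsf S)J_\tau^2g-\mathsf aJ_\tau g .
\]
So $e=\frac1\pi\int_0^\infty r\,\tau^{-1/2}d\tau$, where $r=\mathcal J_\tau h$ and
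\[
h_1=([W,\Sigma]+\mathsf a_{11}\Sigma)J_\tau^2g_2-\mathsf a_{11}J_\tau g_1,\qquad h_2=\mathsf a_{21}(\Sigma J_\tau^2g_2-J_\tau g_1)-\mathsf a_{22}J_\tau g_2 .
\]
The equations for $r$ are $(\tau+W)r_1=h_1-\Sigma r_2-(\mathsf ar)_1$ and $(\tau+W)r_2=h_2-(\mathsf ar)_2$. They give
\[
\|Wr_1\|+\|r_2\|\lesssim\|h_1\|+\|J_\tau h_2\|,\qquad\|Wr_2\|\lesssim\|h_2\|+\|r\|.
\]

In case (i), $J_\tau^2g_2=(1-\tau J_\tau)J_\tau\varphi+J_\tau^2F$, so \eqref{k3} yields $\|J_\tau^2g_2\|_\cZ\lesssim\jb\tau^{-1/2}\mathsf n$. Also $\|J_\tau g_2\|_\sharp+\lambda^{1/2}\|J_\tau g_2\|\lesssim\mathsf n$, so \eqref{k2} yields $\|J_\tau\mathsf a_{22}J_\tau g_2\|\lesssim\mu\jb\tau^{-1/2}\mathsf n$. Hence
\[
\|h_1\|+\|J_\tau h_2\|\lesssim\mu\jb\tau^{-1/2}\mathsf n,\qquad\|h_2\|\lesssim\mu\jb\tau^{-1/2}\|g\|_\sharp .
\]
In case (ii), $h=-\mathsf a(J_\tau W\varphi,0)$, and \eqref{k2} gives
\[
\|r\|\lesssim\|J_\tau h\|\lesssim\mu\jb\tau^{-1/2}\big(\|\varphi\|_\sharp+\lambda^{1/2}\|\varphi\|\big).
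\]
In both cases we also have $\|h\|\lesssim\mu\jb\tau^{-1}\|g\|$. We conclude by \eqref{log}.
\end{proof}

\subsection{Howard's transformation}
We begin the proof of Proposition \ref{how} with some rough bounds. The field $Lu-u\cdot\nabla b+(\nabla\cdot b)u$ is divergence free, and $|\nabla b|\lesssim1$. Projecting \eqref{model} onto gradients, and then using \eqref{acc}, we obtain
\begin{equation}\label{rough}
\|\nabla p\|+\lambda\|Wf\|+\lambda^{1/2}\|\nn f\|\lesssim\|f\|+\lambda\|G\|.
\end{equation}
Introduce
\[
d=\zeta/\sigma,\qquad v=u^h+Sd,\qquad w=u^2/\lambda,\qquad q=(\lambda/\nu)^{1/2}p .
\]
Here $d$ is the vertical displacement and $v$ is a good unknown in the sense of Alinhac \cite{A89}. Then $\sD\cdot(u^h,w)=0$ and
\begin{equation}\label{sc}
Wv+Xq=F^v,\qquad\lambda^2Ww+Yq+\beta^2\sigma d=\lambda F^2,\qquad Wd-w=F^d,
\end{equation}
where $F^d=\sigma^{-1}(F^\zeta-[W,\sigma]d)$ and $F^v=F^h+SF^d+[W,S]d$.

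Our aim is to bound the finite quantity
\[
\cE=\|(\tilde v,\tilde d)\|_\cZ+\lambda\|\tilde w\|+\lambda^{1/2}\|f\|+\|G\|.
\]
For $j=0,1$, let $\cO_j$ denote any function $g$ with
\[
\|W^jg\|\lesssim\mathcal D:=\ell(\|G\|+\mu\cE).
\]
Both classes are stable under multiplication by smooth functions of $(S,\sigma)$. If $g=\cO_1$, then $(g,\nn g)=\cO_0$.

By Lemma \ref{calc}, $\|f\|_\sharp+\|\nn d\|_\sharp\lesssim\cE$. Hence \eqref{H2}, \eqref{com}, \eqref{k2} and \eqref{rough} give
\[
\|(F^v,F^2,F^d)\|_\sharp+\lambda\|(F^v,F^2,F^d)\|\lesssim\|G\|+\mu\cE .
\]
By \eqref{k1}, $W^{-1/2}(F^v,F^2,F^d)=\cO_0$.

For $a=S$ or $a=\sigma$ we have $[J_\tau,a]=-J_\tau[W,a]J_\tau$, so $\|W[J_\tau,a]d\|\lesssim\mu\|(J_\tau d,\nn J_\tau d)\|$. The last norm is $\lesssim\jb\tau^{-1/2}\cE$ by \eqref{k3}. It is also $\lesssim\lambda^{-2}\jb\tau^{-1}\cE$, by \eqref{grad} and \eqref{rough}. Therefore
\begin{equation}\label{ad}
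W^{-1/2}(ad)=a\tilde d+\cO_1 .
\end{equation}

Now define $\su=(\su^h,\su^2)=\cT_1^{-1/2}(u^h,w)$, so that $\sD\cdot\su=0$ exactly. Apply Lemma \ref{root}(i) with $w=Wd-F^d$. Here $\mathsf n+\lambda\|w\|_\sharp\lesssim\cE$. Together with \eqref{ad}, this gives
\begin{equation}\label{tu}
\su^h=\tilde v-\tfrac12S\tilde d+\cO_1,\qquad\su^2=\tilde w+\cO_0,\qquad\lambda\su^2=\lambda\tilde w+\cO_1 .
\end{equation}
Next we compute $\sD\tilde q=\cT_2^{-1/2}\sD q$. By \eqref{sc},
\[
(Yq,Xq)=(\lambda F^2-\beta^2\sigma d,\ F^v-Wv)-\lambda(Wu^2,0).
\]
Apply part (i) of Lemma \ref{root} to the first pair, where again $\mathsf n\lesssim\cE$. Apply part (ii) to the second. We obtain
\begin{equation}\label{tq}
X\tilde q=-W\tilde v+\cO_0,\qquad Y\tilde q=-\beta^2\sigma\tilde d-\lambda^2W\tilde w+\tfrac12S\cdot\tilde v+\cO_1+\lambda\cO_0 .
\end{equation}

Insert \eqref{tu} into \eqref{tq}, using $W\tilde d=\tilde w+\cO_0$ and $[W,S]\tilde d=\cO_0$. In the vertical equation the coefficient of $\tilde d$ becomes $\varsigma$. Since $\varsigma\ge c_0$, the $\cO_1$ term of that equation can be absorbed into a new unknown $\sd=\tilde d+\cO_1$. The result is
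\begin{equation}\label{new}
\left\{\begin{aligned}
W\su^h+\tfrac12S\su^2+X\tilde q&=\cO_0,\\
\lambda^2W\su^2-\tfrac12S\cdot\su^h+\varsigma\sd+Y\tilde q&=\lambda\cO_0,\\
W\sd-\su^2&=\cO_0,\\
X\cdot\su^h+Y\su^2&=0 .
\end{aligned}\right.
\end{equation}

\subsection{The energy estimate}
By \eqref{com}, the third equation gives $W(\sqrt\varsigma\,\sd)-\sqrt\varsigma\,\su^2=\cO_0$. Test this with $\mathsf M(\sqrt\varsigma\,\sd)$, and test the first two equations with $\mathsf M\su^h$ and $\mathsf M\su^2$. The pressure drops out. The coupling terms are antisymmetric, so they cancel in case (a). In case (b) they leave $O(\mu)\|(\su^h,\lambda\su^2,\sd)\|^2$, by \eqref{Mc}. Hence \eqref{acc} gives
\begin{equation}\label{en}
(\su^h,\lambda\su^2,\sd)=\cO_0,\qquad\nn(\su^h,\lambda\su^2,\sd)=\cO_0 .
\end{equation}

\subsection{The elliptic estimate}
The $\cZ$ norm also contains $W^{-1}X$, which \eqref{en} does not control. Write $g\equiv g'$ if $W^{-1}(g-g')=\cO_0$. Then $\cO_0$, $\nn\cO_0$ and $W\cO_0$ are all $\equiv0$, and the relation is stable under multiplication by smooth functions of $(S,\sigma)$. By \eqref{int},
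\begin{equation}\label{YW}
YWg\equiv S\cdot Xg\quad\text{and}\quad\lambda XWg\equiv0\qquad\text{if }(g,\nn g)=\cO_0 .
\end{equation}
In particular, $S\cdot X\cO_1\equiv0$.

Put $\sv=\su^h+\frac12S\sd=\tilde v+\cO_1$. The system \eqref{new} gives
\[
W\sv+X\tilde q=\cO_0,\qquad\lambda^2W\su^2+\beta^2\sigma\sd-\tfrac12S\cdot\sv+Y\tilde q=\lambda\cO_0 .
\]
Eliminate $\tilde q$ between these equations, and substitute $\su^2=W\sd+\cO_0$ into the divergence constraint. Using \eqref{YW} and the bound on $XS$, we find
\begin{equation}\label{ell}
X\big(\beta^2\sigma\sd-\tfrac12S\cdot\sv\big)\equiv(S\cdot X)\sv,\qquad X\cdot\sv+\tfrac12S\cdot X\sd\equiv0 .
\end{equation}

We now remove the vortical part of $\sv$. Let $\mathbb Q=\sD\otimes\sD\,(\sD\cdot\sD)^{-1}$ be the projection onto $\sD$-gradients. By \eqref{int}, $(1-\mathbb Q)W\mathbb Q$ and $\mathbb QW(1-\mathbb Q)$ have norm $\lesssim\|A\|_{L^\infty}\lesssim1$. So $[W,\mathbb Q]$ is bounded.

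Let $X^\perp=(-X_3,X_1)$ and $\Pi=X^\perp\otimes X^\perp(\sD\cdot\sD)^{-1}$. Up to sign, the entries of $\Pi$ are entries of $\mathbb Q$, and $\Pi X\tilde q=0$. Hence $W\Pi\sv=\Pi\cO_0+[W,\Pi]\sv$, that is, $\Pi\sv=\cO_1$. Set
\[
Q=\sv-\Pi\sv=\tilde v+\cO_1,\qquad\sd'=\sd-\frac{S\cdot\Pi\sv}{2\beta^2\sigma}=\tilde d+\cO_1 .
\]
Then $X\cdot Q=X\cdot\sv$, and \eqref{ell} holds with $(Q,\sd')$ in place of $(\sv,\sd)$. Moreover, by \eqref{en},
\[
X^\perp\cdot Q=Y(\sD\cdot\sD)^{-1}X^\perp\cdot Y\sv=\cO_0 .
\]
So $X_iQ_j\equiv X_jQ_i$, and \eqref{ell} becomes
\begin{equation}\label{ell2}
\beta^2\sigma X\sd'\equiv\tfrac32(S\cdot X)Q,\qquad\sum_{i,j}c_{ij}X_iQ_j\equiv0,\qquad c=\mathrm{Id}+\frac{3\,S\otimes S}{4\beta^2\sigma}.
\end{equation}

Let $Q'=W^{-1}Q$, so that $YQ'=\cO_0$. Commuting $W$ through $cX$ and $X^\perp$ by \eqref{com} and \eqref{int}, we get
\[
\|c:XQ'\|+\|X^\perp\cdot Q'\|\lesssim\mathcal D+\mu\|XQ'\|.
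\]
The matrix $c$ is symmetric, bounded and uniformly positive. Thus every real $2\times2$ matrix $H$ satisfies Bernstein's classical inequality
\[
|H|^2\le C\big(|c:H|^2+|H_{12}-H_{21}|^2\big)-C'\det H,
\]
with constants depending only on $c_0$ and $\beta$. (In an eigenbasis of $c$, a symmetric $H$ with $c:H=0$ has $-\det H\gtrsim|H|^2$. The general case follows by projecting onto such matrices.) For $H=XQ'$ the determinant has zero integral in $(x,z)$. Hence $\|XQ'\|\lesssim\mathcal D$.

By \eqref{grad}, $XQ\equiv0$, and then $X\sd'\equiv0$ by \eqref{ell2}. With \eqref{en}, this means that $\|(Q,\sd')\|_\cK\lesssim\mathcal D$. Consequently
\[
\|(\tilde v,\tilde d)\|_\cZ+\lambda\|\tilde w\|\lesssim\mathcal D,\qquad\|f\|_\sharp\lesssim\mathcal D .
\]
Finally, write $f=\tau J_\tau f+J_\tau Wf$, with $\tau$ a large constant multiple of $1/\lambda$. By \eqref{rough}, $\lambda^{1/2}\|f\|\lesssim\|f\|_\sharp+\|G\|$. Altogether $\cE\lesssim\ell\|G\|+\mu\ell\cE$, and the last term is absorbed if $c_1$ is small. This proves Proposition \ref{how}.

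\section{Estimates on the remainder and on nonzero modes}\label{s6}
For $r=(r^u,r^\zeta)$, consider the linearized system
\begin{equation}\label{linz}
\bar Lr+\mathcal Ar+r^u\cdot\nabla\bar f+(\nabla q,0)=g,\qquad\nabla\cdot r^u=0,
\end{equation}
in the following two situations.
\begin{itemize}
\item[(a)] $\bar f$ is the approximate solution of Section \ref{sboot}, the time interval is $[t_0,t_1]\subset[0,T]$ with $t_0=0$, and the weight is $\mathsf w=1$.
\item[(b)] \eqref{bh} holds, $\bar f$ stands for the true zero mode $f_0$, and $r,g$ have zero mean in $x$. The interval is $[t_0,t_1]\subset[T_1,T^*]$ with $t_0=T_1$, and $\mathsf w=e^{\lambda_*(t-T_1)}$.
\end{itemize}
In case (b), \eqref{bar} holds with $\mathcal R=\cF$.

\begin{proposition}\label{poly}
There is $C_N=C_N(N,\delta,\beta)$, independent of $M$ and $n$, such that in both cases
\[
\|\mathsf wr\|_{L^\infty H^N}\le\nu^{-C_N}\big(\|r(t_0)\|_{H^N}+\|\mathsf wg\|_{L^2H^{N-1}}\big).
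\]
\end{proposition}

In case (a), we split $[0,T]$ at the times $R,R^2,\dots$ into at most $2+1/\delta$ intervals. On an interval $I$ with right endpoint $t_I$ we take $\lambda=C_1\ell/t_I$. Here $C_1\ge1$ is a constant, which matters only in Section \ref{s7}. Thus $R^{-1}\le\lambda\jb t\le R$ on $I$, and $e^{\lambda|I|}\le\nu^{-C_1}$. In case (b), we take $I=[t_0,t_1]$ and $\lambda=\lambda_*$. In both cases $\epsilon/\lambda\lesssim R^{-C_*}$ and $\nu\lesssim R^3\lambda^3$.

\subsection{Straightening the mean isopycnals}\label{ver}
Write $h=O(\alpha)$ if $|\Gamma^jh|\lesssim R^C\alpha$ on $I$, for the boundedly many $j$ that occur below. In case (b), at most ten derivatives occur. In this notation $\partial_y$ costs a factor $1/\lambda$ on nonzero modes, and nothing on zero modes. Propositions \ref{app} and \ref{pz}, with \eqref{l1}, \eqref{res} and \eqref{bh2}, give
\[
\bar f=O(\epsilon),\qquad\bar u^2_{\neq}=O(\epsilon\lambda),\qquad(\bar Z,\partial_t\bar Z,\partial_t\bar V)=O(\epsilon\lambda^{1/2}),\qquad\mathcal R=O(\nu^{10}).
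\]
In case (b), all nonzero modes of the background vanish. In case (a),
\[
\Delta\bar p+\beta^2\partial_y\bar\zeta=-2\partial_x\bar u^2-\partial_i\bar u^j\partial_j\bar u^i+\nabla\cdot\mathcal R^u .
\]
Since $\partial_y\bar u^2=-\nabla_h\cdot\bar u^h$, the right side is $\lesssim R^C\epsilon$ in $L^2$. Inverting $\Delta$ gives $\bar p_{\neq}=O(\epsilon\lambda)$. Now substitute $\partial_y=\Gamma_2-t\partial_x$ into this equation and into $\nabla\cdot\bar u=0$. We find
\begin{equation}\label{hyd}
\bar p_{\neq}=\beta^2\jb t^{-1}\partial_x^{-1}\bar\zeta_{\neq}+O(\epsilon\lambda^2),\qquad\bar u^2_{\neq}=\jb t^{-1}\partial_x^{-1}\nabla_h\cdot\bar u^h_{\neq}+O(\epsilon\lambda^2).
\end{equation}

The mean vertical velocity $\bar u_0^2$ is too large for \eqref{H2}. We remove it by the change of variable
\[
y'=y-\psi(t,y,z),\qquad\psi=\bar\zeta_0=O(\epsilon\lambda^{1/2}).
\]
This is a partial version of the classical isopycnal coordinates. Primes denote derivatives in the variables $(t,x,y',z)$; in particular $D_t'=\partial_t'+y'\partial_x$. The chain rule gives
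\begin{equation}\label{chain}
\bar L=L+\nu\,O(\epsilon\lambda^{1/2})\nabla'^2,\qquad L=\partial_t'+b\cdot\nabla'-\nu\Delta',\qquad b=(y+\bar u^1,\bar Ly',\bar u^3).
\end{equation}
We take $\sigma=1-\partial_{y'}\bar\zeta_{\neq}$, and note that
\[
S=(1,0)+\partial_{y'}\bar u^h_{\neq}+\partial_{y'}(\bar V,\bar u_0^3).
\]
We define $B$ by $-\lambda Br=r^h\cdot\nabla_h\bar f+(0,r^2\partial_y\bar u^2,0,0)$.

\begin{lemma}\label{hyp}
In the new variables, these coefficients satisfy the hypotheses of Proposition \ref{how} with $\mu=R^{-1}$.
\end{lemma}
\begin{proof}
Let $\cS(\alpha)$ be the class of sums $h_1+h_2$ with
\[
h_1=O(\alpha),\qquad D_t'h_1=O(\lambda\alpha),\qquad h_2=O(\lambda^{1/2}\alpha).
\]
We have $\cS(\alpha)\cS(\alpha')\subset\cS(\alpha\alpha')$. Each class is preserved by averaging in $x$, by $\partial_x^{-1}$ and by $\Gamma'$. It is also preserved by $\Gamma$, because $\Gamma-\Gamma'=O(\epsilon\lambda^{1/2})\partial_y$ gains a factor $\lambda^{1/2}$. In case (a), $t\in\cS(1/\lambda)$ and $\jb t^{-1}\in\cS(\lambda)$.

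Put $\mathcal Q=(\bar u_{\neq}\cdot\nabla\bar f_{\neq})_0-\bar u_{\neq}\cdot\nabla\bar f_0=O(\epsilon\lambda)$. Up to $O(\nu^{10})$, equation \eqref{bar} gives
\begin{equation}\label{slow}
\bar L\bar f_{\neq}=\mathcal Q-\mathcal A\bar f_{\neq}-(\nabla\bar p_{\neq},0),\qquad\bar L\bar V=-\mathcal Q^1-\mathcal Q^\zeta,\qquad b^2=\bar u^2_{\neq}+\mathcal Q^\zeta .
\end{equation}
In particular $b^2=O(\epsilon\lambda)$. Hence $L-D_t'$ maps $O(\alpha)$ to $O(\lambda\alpha)$, while $\bar L-L$ maps $O(\alpha)$ to $O(\lambda^{5/2}\alpha)$. It follows that $|h|_{1/2}\lesssim R^C\alpha$ for $h\in\cS(\alpha)$.

Let $h=(\bar u^h_{\neq},\bar\zeta_{\neq})$. By \eqref{slow}, $D_t'(h,\bar V)=O(\epsilon\lambda)$. So $h$ and $\bar V$ lie in $\cS(\epsilon)$, and so does $\bar Z$ by its size. Then \eqref{hyd} gives $\bar p_{\neq},\bar u^2_{\neq}\in\cS(\epsilon\lambda)$. Returning to \eqref{slow}, we get $\mathcal Q,b^2,Lh\in\cS(\epsilon\lambda)$. Therefore
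\[
L\partial_{y'}h=\partial_{y'}Lh-\partial_{y'}b\cdot\nabla'h\in\cS(\epsilon),\qquad L\partial_{y'}(\bar V,\bar u_0^3)=O(\epsilon\lambda^{1/2}).
\]
Thus every entry in the first term of \eqref{H2} lies in $\cS(\epsilon/\lambda)$. The other two terms of \eqref{H2} are $\lesssim R^C\epsilon/\lambda$, because
\[
(S-(1,0),\sigma-1)=O(\epsilon/\lambda),\qquad D_t'(S,\sigma)=O(\epsilon),\qquad\nu\lesssim R^3\lambda^3.
\]
Condition \eqref{H1} holds since $\beta>\frac12$. In case (b), $\partial_{y'}(b-y'e_1,S,\sigma)=O(\epsilon)$, as required.
\end{proof}

\subsection{Proof of Proposition \ref{poly}}
Let $\|\cdot\|$ be the space-time $L^2$ norm on $I\cap[t_0,t_1]$, with weight $e^{-\lambda(t-\inf I)}$ in case (a) and $\mathsf w$ in case (b). Suppose first that $r$ vanishes at $\inf I$. Since $|\nabla\bar f|\lesssim1$, the argument for \eqref{rough} bounds $\nabla q$ and $\bar Lr$. Testing $\bar Lr$ with $r$ and with $\nu\Delta r$, we obtain
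\begin{equation}\label{rough2}
\|\nabla q\|+\|\bar Lr\|+\nu^{1/2}\|\nabla r\|+\nu\|\nabla^2r\|\lesssim\|r\|+\|g\|.
\end{equation}

The Piola transform $u'=(1-\partial_y\psi)^{-1}(r^1,r^u\cdot\nabla y',r^3)$ satisfies $\nabla'\cdot u'=0$. We have $u'=(\mathrm{Id}+E)r^u$, where $E$ is independent of $x$ and $(E,\partial_tE)=O(\epsilon\lambda^{1/2})$. Also $\nabla'-\nabla=O(\epsilon\lambda^{1/2})\nabla$, and $(S,\sigma)$ differs from $((1,0)+\partial_y\bar u^h,1-\partial_y\bar\zeta)$ by $O(\epsilon\lambda^{1/2})$. By \eqref{chain} and \eqref{rough2}, the pair $(u',r^\zeta)$, multiplied by the weight, therefore solves \eqref{model} with
\[
\lambda\|G\|_{L^2}\lesssim\|g\|+R^C\epsilon\lambda^{1/2}(\|r\|+\|g\|).
\]
Proposition \ref{how} gives
\[
\|r\|\lesssim\ell\lambda^{-3/2}\|g\|+\ell R^C\frac\epsilon\lambda\|r\|,
\]
and the last term is absorbed.

For general data, apply this to $\chi(t)r$, where $\chi$ rises from $0$ to $1$ during the first unit of time, and use Gr\"onwall's inequality on that unit. We obtain
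\[
\|r\|\le\nu^{-2}\big(\|r(\inf I)\|_{L^2}+\|g\|\big).
\]
Since $\|\bar f\|_{H^N}\le\nu^{-N}$, the $H^N$ energy estimate for \eqref{linz} gives
\[
\tfrac d{dt}\|\mathsf wr\|_{H^N}^2+\nu\|\mathsf w\nabla r\|_{H^N}^2\le\nu^{-3N}\big(\|\mathsf wr\|_{H^N}^2+\|\mathsf wg\|_{H^{N-1}}^2\big).
\]
By interpolation, the first term on the right is bounded by the dissipation plus $\nu^{-C(N)}\|\mathsf wr\|_{L^2}^2$. Integration in time proves the claim on $I$. In case (a), removing the weight costs $\nu^{-C_1}$, and we iterate over the boundedly many intervals. \qed

\subsection{Proof of Proposition \ref{boot} and Theorem \ref{thm1}}\label{close}
Take $M=10(N+C_N)$. For $t\le T_1$, the difference $r=f-\bar f$ solves \eqref{linz} with $g=-r^u\cdot\nabla r-\mathcal R$. By \eqref{bh1}, \eqref{res} and Proposition \ref{poly}(a),
\[
\|r\|_{H^N}\le\nu^{2M-C_N-1}\le\nu^M .
\]
If $T^*\ge T_1$, this and \eqref{res} give $\|f_{\neq}(T_1)\|_{H^N}\le2\nu^{M-N}$.

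For $t\ge T_1$, the function $r=f_{\neq}$ solves \eqref{linz} around $f_0$, with $g=-(u_{\neq}\cdot\nabla f_{\neq})_{\neq}$. By \eqref{bh2} and Proposition \ref{poly}(b),
\[
e^{\lambda_*(t-T_1)}\|f_{\neq}\|_{H^N}\le\nu^{M-N-C_N-1}\le\nu^{M/2}.
\]
Proposition \ref{pz} bounds $\|f_0\|_{H^N}$, so Proposition \ref{boot} is proved.

Now \eqref{esta} follows from \eqref{c1}, and \eqref{estb}--\eqref{estc} follow from Proposition \ref{pz}. Moreover,
\[
\|f_{\neq}\|_{W^{1,\infty}}\lesssim\epsilon\jb te^{-\nu^{1/3}t/200}\lesssim\nu^{\gamma-1/3}.
\]
With Proposition \ref{pz}, this gives \eqref{estd} and the convergence as $t\to\infty$. \qed

\section{Sharpness of the threshold}\label{s7}
We prove Theorem \ref{thm2}. Fix $\max\{\gamma,0\}<\gamma'<\frac13$, and set
\[
a=\nu^{\gamma'},\qquad T=a^{-1}(\beta^2/\varrho-1)^{1/2},\qquad\Lambda=R^{2C_*+2},\qquad\epsilon=a\Lambda^{-1/2},\qquad N=50 .
\]
If $\delta$ is small enough, then \eqref{par} holds, $\nu T^3\Lambda\le1$ and $a\Lambda\le\nu^\gamma$.

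Let $\varphi$ be a real Schwartz function with $\operatorname{supp}\hat\varphi\subset[-1,1]$ and $\varphi(0)=\max|\varphi|=1$. Take $\theta_{in}=0$ and
\[
u_{in}=a\,\varphi(y)\big(-\Lambda^{-1}\varphi'(z/\Lambda)\sin x,\ 0,\ \varphi(z/\Lambda)\cos x\big).
\]
This field is divergence free and has zero mean in $x$. It satisfies $\|u_{in}\|_{H^s}\lesssim a\Lambda^{1/2}\ll\nu^\gamma$ and $\|f(0)\|_\Lambda\lesssim\epsilon$. We apply Proposition \ref{app} with $f_1(0)=f(0)$.

The first term has $u_1^2=\zeta_1=0$ and no pressure, so $(D_t-\nu\Delta)u_1=0$. Hence, in the notation of Section \ref{ver},
\[
u_1^3=a\varphi(y)\varphi(z/\Lambda)\cos(x-ty)+O(a\nu T^3).
\]
For $j\ge2$, Bernstein's inequality gains a factor $\Lambda^{-1/2}$, so $\|u_j^3\|_{L^\infty}\lesssim R^C\Lambda^{1/2}\epsilon^2T\lesssim R^C\epsilon$. Therefore
\begin{equation}\label{lead}
\bar f=\big(0,0,a\varphi(y)\varphi(z/\Lambda)\cos(x-ty),0\big)+O(\epsilon).
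\end{equation}
In particular $|\nabla\bar f|\lesssim1$.

We now check that Proposition \ref{poly}(a) holds for this background. The bounds on $\bar u^2_{\neq}$, $\bar Z$ and $\bar V$, and the formulas \eqref{hyd}, are unchanged. Indeed, in $\partial_i\bar u^j\partial_j\bar u^i$ and in $\nabla_h\cdot\bar u^h$, each $\bar u^3$ comes with a derivative $\partial_z$.

Let $\Phi=a\varphi(y')\varphi(z/\Lambda)\cos(x-ty')$. Then $\bar u^3_{\neq}-\Phi=O(\epsilon)$, $D_t'\Phi=0$ and $\Phi\in\cS(\lambda)$. Since $\nu T^3\le\Lambda^{-1}$, we also have
\[
\partial_z\Phi,\ \partial_z'\Phi,\ \nn\Phi,\ X\Phi\in\cS(\epsilon).
\]
Repeat the proof of Lemma \ref{hyp} with $\bar u^3_{\neq}-\Phi$ in place of $\bar u^3_{\neq}$ in $h$. In $\mathcal Q$ and in $L\Phi$, the new terms are $\nu\Delta'\Phi$, the products of $\Phi$ with $\partial_z\bar f$, and the products of $\partial_x\Phi$, $\partial_y\Phi$, $\partial_z\Phi$ with coefficients of size $\epsilon$, $\epsilon\lambda$, $\lambda$, respectively. As in that proof, they are first seen to be $O(\epsilon\lambda)$ and then to lie in $\cS(\epsilon\lambda)$. Consequently
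\[
L\partial_{y'}\Phi=\partial_{y'}L\Phi-\partial_{y'}b\cdot\nabla'\Phi\in-\partial_x\Phi+\cS(\epsilon).
\]
The only contributions to \eqref{H2} that are not $\lesssim R^C\epsilon/\lambda$ are thus the terms $\pm\lambda^{-1}\partial_x\Phi$ in $\lambda^{-1}\nabla_h'b^h$, $B$ and $\lambda^{-1}LS$. They satisfy
\[
|\lambda^{-1}\partial_x\Phi|_1\le\frac a\lambda+R^{-1}\le\frac{aT}{C_1\ell}+R^{-1}.
\]
Moreover, $\sigma=1+o(1)$ and $|S|^2\le1+a^2T^2+o(1)=\beta^2/\varrho+o(1)$. As $\varrho>\frac14$, condition \eqref{H1} holds with $c_0=c_0(\beta,\varrho)$. Choosing $C_1=C_1(\beta,\varrho)$ large makes $\mu\ell\le c_1$. The proof of Proposition \ref{poly}(a) now applies, with $C_N$ depending also on $\varrho$.

The first step of Section \ref{close}, now with $r(0)=0$, shows that the solution exists on $[0,T]$ and satisfies $\|f-\bar f\|_{H^N}\le\nu^M$. By \eqref{lead}, uniformly in space,
\[
\partial_yu^3(T)=aT\varphi(y)\varphi(z/\Lambda)\sin(x-Ty)+o(1),\qquad\partial_y(u^1,\theta)(T)=o(1).
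\]
Hence $\|\partial_yu^3(T)\|_{L^\infty}\to aT$ and $\inf\mathrm{Ri}(T)\to\beta^2/(1+a^2T^2)=\varrho$. \qed

\section{Appendix}
\begin{proof}[Proof of Lemma \ref{disp}]
The kernel of the multiplier $h(\phi)e^{it\beta\cos\phi}\jb\xi^{-4}$ is a constant times
\[
\int_0^{2\pi}e^{it\beta\cos\phi}h(\phi)\Psi(y\sin\phi+z\cos\phi)\,d\phi,\qquad\Psi(r)=\int_0^\infty e^{i\rho r}\jb\rho^{-4}\rho\,d\rho .
\]
The function $\Psi$ is bounded, and two integrations by parts give $|\Psi'(r)|\lesssim\jb r^{-2}$. The argument of $\Psi$ is monotone on at most three intervals that cover $[0,2\pi]$. So the amplitude has bounded variation, uniformly in $(y,z)$.

By van der Corput's lemma, $e^{it\beta\cos\phi}$ has a primitive of size $O(\jb t^{-1/2})$. The function $\sin\phi\,e^{it\beta\cos\phi}$ has a primitive of size $O(\jb t^{-1})$. Integration by parts proves \eqref{d1}.

For \eqref{d2}, let $\mathsf T=|\sin\phi|^{1/2}\jb\xi^{-2}e^{\pm it\beta\cos\phi}$. By the kernel bound with $h=\operatorname{sgn}(\sin\phi)$, the operator $\mathsf T(t)\mathsf T(t')^*$ maps $L^1$ to $L^\infty$ with norm $\lesssim\jb{t-t'}^{-1}$. Schur's test and duality give
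\[
\|\mathsf T\|_{L^2\to L^2(0,T';L^\infty)}\lesssim(\ln T')^{1/2}.
\]
Suppose that $|\hat g|\le\jb\xi^{-4}$. On the set $|\sin\phi|\ge1/T'$, the function $|\sin\phi|^{-1/2}\jb\xi^2\hat g$ has $L^2$ norm $\lesssim(\ln T')^{1/2}$. This part of $g$ therefore contributes $O(\ln T')$. The rest of $\hat g$ has $L^1$ norm $\lesssim1/T'$, and contributes $O(1)$.
\end{proof}

\end{document}
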